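\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cone}{\mathcal{C}_\Lambda}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Bourgain's constant in nondivergence form]{Bourgain's constant for\\ nondivergence form operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n-b(n,\Lambda)$ be the supremum of the Hausdorff dimensions of harmonic measures, over all domains in $\RR^n$ and all operators $\sum a_{ij}\partial_{ij}$ with ellipticity ratio at most $\Lambda$. For the Laplacian, Bourgain (1987) showed that $b(n,1)>0$, and Colbrook--Sadeghi and Badger--Jain (2026) showed that $b(n,1)>1-e^{-2}$. Assuming no regularity of the coefficients or the domain, we prove that
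\[ c^n\Lambda^{1-n}\leq b(n,\Lambda)\leq C_n\Lambda^{1-n}\]
for all $n\geq 2$ and $\Lambda\geq 1$, with $c>0$ absolute. One boundary set carries all of these measures at once. We also prove that the dimension-free gap is unstable: for each fixed $\Lambda>1$, the constant $b(n,\Lambda)$ decays exponentially in $n$.
\end{abstract}

\maketitle

\section{Introduction}

A diffusion started inside a domain $\Omega\subsetneq\RR^n$ may use only a small part of the boundary to get out, and a basic problem of potential theory is to decide how large that part can be. Its size is measured by the \emph{upper Hausdorff dimension} $\overline{\dim}_H\,\omega$ of the exit law $\omega$, the least dimension of a Borel set that carries $\omega$. For Brownian motion, Bourgain \cite{Bourgain} proved that $\overline{\dim}_H\,\omega\leq n-b_n$ on every domain, for some $b_n>0$. The optimal gap, \emph{Bourgain's constant}, equals $1$ in the plane \cite{JW} and is less than $1$ in higher dimensions \cite{Wolff}. Colbrook and Sadeghi \cite{CS} and Badger and Jain \cite{BJ} recently proved that $b_n>1-e^{-2}$ for all $n$. Bourgain's theorem also holds for the heat equation \cite{BG}. For divergence form operators, the dimension can be arbitrarily close to $n$ when the ellipticity is unrestricted \cite{Sweezy}; see \cite{GM} for bounds in the plane.

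This paper concerns operators $L=\sum a_{ij}(x)\partial_{ij}$ in \emph{nondivergence form}. We know of no earlier bound below $n$ for this class on arbitrary domains. The proofs for the Laplacian use Newtonian potentials and capacity, and these do not govern $L$. Its Green function is not symmetric, its polar sets depend on the coefficients, and its harmonic measure can be singular on a smooth domain \cite{MMS}. We prove Bourgain's theorem for these operators and find the exact order of the gap in terms of the ellipticity.

Let $n\geq 2$, and let $\Cone$ be the convex cone of positive definite symmetric matrices with $\lambda_{\max}\leq\Lambda\lambda_{\min}$. A \emph{$\Lambda$-martingale in $\Omega$} is a continuous local martingale $X$, started at a point of $\Omega$ and stopped at its first exit time $\tau$, such that
\[ d\langle X\rangle_t=a_t\,dt,\qquad a_t\in\Cone,\qquad \tr a_t=1\qquad(t<\tau).\]
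Its \emph{exit law} is $\omega(E)=\PP(\tau<\infty,\,X_\tau\in E)$. If $a:\Omega\to\Cone$ is continuous, the harmonic measure of $L$ is the exit law of the diffusion generated by $L/(2\tr a)$. If $a$ is only measurable, the diffusion need not be unique, and the definition covers every choice. Put
\[b(n,\Lambda)=n-\sup\overline{\dim}_H\,\omega,\]
where the supremum runs over all domains and all $\Lambda$-martingales. Thus $b(n,1)=b_n$.

\begin{theorem}\label{main} There is an absolute constant $c>0$ with the following property. For every $n\geq2$, $\Lambda\geq1$, and domain $\Omega\subsetneq\RR^n$, there is a Borel set $Z\subset\partial\Omega$ with
\[\dim_H Z\leq n-c^n\Lambda^{1-n}\]
that carries the exit law of every $\Lambda$-martingale in $\Omega$. In particular, $b(n,\Lambda)\geq c^n\Lambda^{1-n}$.
\end{theorem}

\begin{theorem}[large ellipticity]\label{sharp} For every $n\geq 2$, there is $C_n<\infty$ such that $b(n,\Lambda)\leq C_n\Lambda^{1-n}$ for all $\Lambda\geq 1$.
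\end{theorem}

\begin{theorem}[large dimension]\label{high} For every $\Lambda>1$, there is $\gamma>0$ such that $b(n,\Lambda)\leq e^{-\gamma n}$ for all sufficiently large $n$.
\end{theorem}

Hence $b(n,\Lambda)$ is comparable to $\Lambda^{1-n}$ in each dimension. For each $\Lambda>1$, however close to $1$, the quantity $\log(1/b(n,\Lambda))$ grows linearly in $n$, while for $\Lambda=1$ it stays bounded. The examples behind Theorems \ref{sharp} and \ref{high} are classical harmonic measures. The domain is a ball minus a self-similar Cantor set, and the coefficients are smooth in the domain.

Bourgain's proof rests on an alternative: at each scale, either the boundary screens out the diffusion or it leaves room for an efficient cover. We express this alternative through the \emph{torsion function} $T$, which bounds the expected lifetime of every $\Lambda$-martingale. At a typical exit point, few scales $r$ have $T\ll r^2$. At a positive proportion of the others, we touch $-\log T$ from below by paraboloids. The new contact points fill a fraction $c^n\Lambda^{1-n}$ of the nearby volume that was not already in contact, and they never lie on the boundary. This gives Theorem \ref{main}. For the examples, we first build supersolutions whose Laplacian is very negative on a large set. By duality, some diffusion spends very little time in that set. We then adjust the diffusion so that it reaches all parts of the set with comparable probability.

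In \S\ref{sec:contact}, we study the contact sets. In \S\ref{sec:exit}, we prove the screening estimate, and Theorem \ref{main} follows in \S\ref{sec:main}. In \S\ref{sec:above}, we reduce upper bounds on $b(n,\Lambda)$ to the existence of suitable supersolutions. These are built in \S\ref{sec:sharp} and \S\ref{sec:high}. Two remaining questions are stated in \S\ref{sec:coda}.

\section{Torsion functions and their contact sets}\label{sec:contact}

Balls are open, $B_r=B(0,r)$, and $|E|$ denotes Lebesgue measure. The operator
\[F(H)=\max\{\tr(aH):a\in\Cone,\ \tr a=1\}\]
is convex and uniformly elliptic. Fix a smoothly bounded open set $U\subset B_1$. By Perron's method and the Evans--Krylov theorem (see \cite{CC}), the equation $F(D^2u)=\text{const}$ has a unique solution in $C^2(U)\cap C(\overline U)$ with given continuous boundary values. The \emph{torsion function} $T=T_U$ solves
\[F(D^2T)=-1\ \text{ in }U,\qquad T=0\ \text{ off }U.\]
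By the comparison principle, $0<T\leq1$ in $U$, and $T_U$ increases with $U$. Write
\[w=-\log T\in[0,\infty],\qquad S(x,r)=\sup_{B(x,r)}T.\]

\begin{definition} The \emph{contact set} $A(r)$ consists of all $y\in U$ such that $|\nabla w(y)|\leq1/r$ and
\[ w(z)\geq w(y)+\nabla w(y)\cdot(z-y)-\frac{|z-y|^2}{2r^2}\quad\text{whenever }|z-y|\leq12r.\]
\end{definition}

These sets are closed in $U$ and grow as $r$ decreases. The definition gives
\begin{equation}\label{slow} T(z)\leq e^{7|z-y|/r}\,T(y)\quad\text{if $y\in A(r)$ and $|z-y|\leq12r$.}\end{equation}
Through \S\ref{sec:main}, we set $m=10^4$ and $r_k=m^{-k}$. Note that $m^2>e^{15}$ and $e^{77}<m^{12}<e^{111}$. We also use a parameter $0<\eta\leq1$, which will be fixed in Lemma \ref{screen}.

The next lemma is a local, logarithmic version of Mooney's measure estimate \cite{Mooney}. The device of sliding paraboloids tangent to an envelope, so that the contact points are new, is his; also see \cite{Savin}. Contact arguments for the Laplacian appear in \cite{CS,BJ}.

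\begin{lemma}[new contact points]\label{contact} Suppose that
\begin{equation}\label{good} S(x,r)>\eta r^2\quad\text{and}\quad S(x,10r)\leq m^{12}S(x,r).\end{equation}
Then, with $\delta=(c_1\eta)^n\Lambda^{1-n}$ and $0<c_1<1$ absolute,
\[|B(x,10r)\cap A(r/m)\setminus A(r)|\geq\delta\,|B(x,r)\setminus A(r)|.\]
\end{lemma}

\begin{proof} Replacing $T$ by $r^{-2}T(x+r\,\cdot)$, we may assume that $x=0$ and $r=1$. Write $A=A(1)$ and $q=111$. On $B_3$, define
\[\Gamma(z)=\sup_{y\in A\cap B_3}\left(w(y)+\nabla w(y)\cdot(z-y)-\tfrac12|z-y|^2\right),\]
or $\Gamma=0$ if $A\cap B_3$ is empty. Each paraboloid in the supremum is $7$-Lipschitz on $B_3$ and lies below $w$ there. Hence $\Gamma$ is finite and $7$-Lipschitz, $\Gamma=w$ on $A\cap B_3$, and $\Gamma+\frac12|\cdot|^2$ is convex.

Let $E$ be the set of points of $B_1\setminus A$ at which $\Gamma$ is differentiable. Put $p=\nabla\Gamma$ on $E$ and $p=\nabla w$ on $A\cap B_3$. On both sets, $p(y)+y$ is a subgradient of $\Gamma+\frac12|\cdot|^2$ at $y$. By monotonicity of subgradients, the map $\Psi(y)=y+p(y)/q$ satisfies
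\begin{equation}\label{expand}|\Psi(y)-\Psi(y')|\geq\tfrac12|y-y'|\quad\text{for all }y,y'\in E\cup(A\cap B_3).\end{equation}
In particular, $\Psi(E)\subset B_2$ has outer measure at least $2^{-n}|B_1\setminus A|$.

Fix $z\in\Psi(E)$, and let $y$ minimize $w+\frac q2|\cdot-z|^2$ over $\overline{B_{10}}$. Choose $y_0\in\overline{B_1}$ with $T(y_0)=S(0,1)$. Minimality and \eqref{good} give
\[w(y)+\tfrac q2|y-z|^2\leq w(y_0)+\tfrac92q,\qquad w(y)\geq w(y_0)-q.\]
Thus $|y-z|<4$ and $T(y)\geq\eta e^{-9q/2}$. So $y\in U\cap B_6$ is an interior minimum, and
\[z=y+\nabla w(y)/q,\qquad|\nabla w(y)|\leq4q\leq m,\qquad N:=qI+D^2w(y)\geq0.\]
Minimality now shows that $y\in A(1/m)$. If $y$ belonged to $A$, then $|y-z|\leq 1/q$, so $y\in A\cap B_3$ and $\Psi(y)=z\in\Psi(E)$. This contradicts \eqref{expand}. Hence $y\notin A$.

Choose $a\in\Cone$ with $\tr a=1$ and $\tr(aD^2T(y))=-1$. Since $D^2w=-D^2T/T+\nabla w\otimes\nabla w$,
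\[\tr(aN)\leq q+1/T(y)+16q^2\leq C/\eta,\]
with $C$ absolute. The largest eigenvalue of $a$ is at least $1/n$, so $\det a\geq n^{-n}\Lambda^{1-n}$. The inequality $\det a\det N\leq(\tr(aN)/n)^n$ therefore yields
\[0\leq\det N\leq(C/\eta)^n\Lambda^{n-1}.\]
We have shown that $\Psi(E)$ lies in the image, under the $C^1$ map $y\mapsto y+\nabla w(y)/q$, of the part of $B_{10}\cap A(1/m)\setminus A$ where the absolute Jacobian is at most $(C/\eta)^n\Lambda^{n-1}$. The area formula completes the proof.
\end{proof}

For $k\geq1$, say that scale $k$ is \emph{open} at $x$ if $S(x,r_k)>\eta r_k^2$, and \emph{good} at $x$ if \eqref{good} holds with $r=r_k$. Let $D_k$ be the set of all $x\in\overline{B_1}$ such that at least $k/3$ of the scales $1,\dots,k-1$ are good at $x$ and
\begin{equation}\label{pocket}B(x,r_k/k^2)\cap A(r_k)=\emptyset.\end{equation}

\begin{lemma}[efficient covers]\label{cover} Let $\beta=\delta/(8\cdot41^n)$. The set $D_k$ can be covered by at most $2^{n+1}k^{2n}r_k^{-n}e^{-\beta k/3}$ balls of radius $2r_k$.
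\end{lemma}

\begin{proof} Let $G_j$ be the set of points of $\overline{B_1}$ at which scale $j$ is good. Define
\[\psi_j=\left(1-\frac{2\dist(\cdot,G_j)}{r_j}\right)^+,\qquad h_k=\exp\Big(\beta\sum_{1\leq j<k}\psi_j\Big),\qquad N_k=B_2\setminus A(r_k),\]
with $\psi_j=0$ if $G_j$ is empty. The Lipschitz constant of $\log h_k$ is at most $3/(mr_k)$, so $h_k$ varies by at most a factor $2$ on any ball of radius $10r_k$.

Let $\{x_i\}$ be a maximal $r_k/2$-separated subset of $G_k$. The balls $B(x_i,r_k)$ cover $\{\psi_k>0\}$. The balls $B(x_i,10r_k)$ lie in $B_2$ and overlap at most $41^n$ times. Applying Lemma \ref{contact} at each $x_i$ gives
\[\int_{N_k}\psi_kh_k\leq\frac{4\cdot41^n}{\delta}\int_{N_k\setminus N_{k+1}}h_k=\frac1{2\beta}\int_{N_k\setminus N_{k+1}}h_k.\]
Since $h_{k+1}\leq(1+2\beta\psi_k)h_k$, it follows that
\[\int_{N_{k+1}}h_{k+1}\leq\int_{N_k}h_k\leq\dots\leq|B_2|.\]
If $x\in D_k$, then $B(x,r_k/k^2)\subset N_k$, and $h_k\geq\frac12e^{\beta k/3}$ on that ball. This bounds the size of a maximal $2r_k$-separated subset of $D_k$ as claimed.
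\end{proof}

\begin{lemma}[stopping scale]\label{stop} There is $l_0=l_0(\eta)$ with the following property. Let $l\geq l_0$ and $x\in\overline{B_1}\setminus U$. If scale $l$ and at least $3l/4$ of the scales $1,\dots,l$ are open at $x$, then $x\in D_k$ for some $k\geq l$.
\end{lemma}

\begin{proof} The ratios $S(x,r_{j-1})/S(x,r_j)$, $1\leq j\leq l$, are at least $1$ and have product at most $m^{2l}/\eta$. If $l_0$ is large, at most $l/4$ of them exceed $m^{12}$. Hence at least $l/2-1\geq l/3$ of the scales $1,\dots,l-1$ are good at $x$.

Let $k\in[l,\infty]$ be the first index from $l$ on for which \eqref{pocket} holds. If $k=l$, we are done. Otherwise, pick $y_j\in A(r_j)\cap B(x,r_j/j^2)$ for $l\leq j<k$. For large $l_0$, \eqref{slow} gives
\[T(y_l)\geq e^{-14}S(x,r_l),\qquad T(y_{j+1})\geq e^{-14m/j^2}T(y_j).\]
We may assume that $\sum_{j\geq l_0}14m/j^2\leq1$. Then $T(y_j)\geq e^{-15}\eta r_l^2$ for $l\leq j<k$. Because $T$ is continuous and $T(x)=0$, the index $k$ is finite. Because $m^2>e^{15}$, all scales $l\leq j<k$ are open at $x$. They are also good, since \eqref{slow} gives
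\[S(x,10r_j)\leq e^{77}T(y_j)\leq m^{12}S(x,r_j).\]
So at least $l/3+(k-l)\geq k/3$ of the scales below $k$ are good at $x$.
\end{proof}

\section{Estimates for exit laws}\label{sec:exit}

Let $\Omega\subset B_1$ be open. Exhaust it by smoothly bounded open sets $U_1\Subset U_2\Subset\cdots$, and put $T_\Omega=\lim_i T_{U_i}$. Let $X$ be a $\Lambda$-martingale in $\Omega$ with filtration $(\FF_t)$. By It\^o's formula, $T_{U_i}(X_t)+t/2$ is a local supermartingale while $X$ stays in $U_i$. Optional stopping and the limit $i\to\infty$ give
\begin{equation}\label{life}\EE[\tau-s\mid\FF_s]\leq2T_\Omega(X_s)\quad\text{on }\{\tau>s\}.\end{equation}
In particular, $0<\tau<\infty$ almost surely. Say that scale $k$ is \emph{screened} at $x$ if $T_\Omega\leq\eta r_k^2$ on $B(x,r_k)$. A scale that is not screened is open with respect to $U_i$ for all large $i$.

\begin{lemma}[screening]\label{screen} There is an absolute constant $0<\eta\leq1$ such that, for every $\Lambda$-martingale in $\Omega$, the following holds almost surely. For all large $k$, at most $k/4$ of the scales $1,\dots,k$ are screened at $X_\tau$.
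\end{lemma}

\noindent\emph{Remark.} We take a union bound over the exit time instead of the exit position. This keeps $\eta$ independent of $n$.

\begin{proof} Let $0<\theta<1$ be chosen below. Fix $k\geq1$ and $s>0$. Put $s_j=(s-\theta r_j^2)^+$ for $1\leq j\leq k+1$, put $s_{k+2}=s$, and define
\[Y_j=r_j^{-1}\sup_{s_j\leq t\leq s_{j+1}}|X_t-X_{s_j}|.\]
For $j\leq k$, let $\xi_j$ be the indicator of the event that $s_j>0$, $\tau>s_{j+1}$, and $T_\Omega(X_{s_j})\leq\eta r_j^2$. Put $\xi_{k+1}=0$. Both $Y_j$ and $\xi_j$ are $\FF_{s_{j+1}}$-measurable.

If $s_j>0$, then $s_{j+1}-s_j\geq\theta r_j^2/2$. So \eqref{life} gives
\[\PP(\xi_j=1\mid\FF_{s_j})\leq4\eta/\theta.\]
Next we use the standard $\cosh$ argument (cf.~\cite{Pinelis}). We have $D^2\cosh(\mu|x|)\leq\mu^2\cosh(\mu|x|)I$ and $\tr a_t=1$. Hence $e^{-\mu^2(t-s_j)/2}\cosh(\mu|X_t-X_{s_j}|)$ is a supermartingale for $t\geq s_j$. Optimizing the maximal inequality in $\mu$ gives
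\[\PP(Y_j>v\mid\FF_{s_j})\leq2e^{-v^2/2\theta}\quad(v>0).\]
Define $\alpha$ by $e^{\alpha/5}=4m^2$. By the last two displays and the Cauchy--Schwarz inequality, we can choose first $\theta$ and then $\eta$, both absolute, so that $\EE[e^{\alpha(\xi_j+2Y_j)}\mid\FF_{s_j}]\leq2$. Therefore
\begin{equation}\label{sum}\sum_{j=1}^{k+1}(\xi_j+2Y_j)\leq k/5\end{equation}
fails with probability at most $2^{k+1}(4m^2)^{-k}$. There are at most $km^{2k+2}/\theta$ multiples $s$ of $\theta r_{k+1}^2$ in $(0,k]$. By the Borel--Cantelli lemma, almost surely \eqref{sum} holds for all of them once $k$ is large.

Take the multiple $s$ with $s-\theta r_{k+1}^2<\tau\leq s$. Then $X_s=X_\tau$. Suppose that $j\leq k$, $\theta r_j^2<\tau$, and scale $j$ is screened at $X_\tau$. Then either $\xi_j=1$ or
\[1\leq|X_{s_j}-X_\tau|/r_j\leq\sum_{i=j}^{k+1}m^{j-i}Y_i.\]
Summing over $j$ and using \eqref{sum}, we find at most $k/5$ such scales. The number of $j$ with $\theta r_j^2\geq\tau$ is finite and independent of $k$.
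\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

First let $\Omega\subset B_1$ be any open set, and fix $\eta$ from Lemma \ref{screen}. Let $E_{l,i}$ be the set of $x\in\partial\Omega$ at which scale $l$ and at least $3l/4$ of the scales $1,\dots,l$ are open with respect to $U_i$. These sets are relatively open and increase with $i$. Define
\[E_l=\bigcup_iE_{l,i},\qquad Z=\limsup_{l\to\infty}E_l.\]
By Lemma \ref{screen}, every $\Lambda$-martingale in $\Omega$ exits through $Z$ almost surely.

Suppose that $\dim_HZ>s>n-\beta/(3\log m)$. Frostman's lemma \cite[Theorem 8.8]{Mattila} gives a probability measure $\nu$ on $Z$ with $\nu(B(x,r))\leq Cr^s$ for all balls. For $l\geq l_0$, Lemmas \ref{cover} and \ref{stop}, applied to $U_i$, give
\[\nu(E_{l,i})\leq C'\sum_{k\geq l}k^{2n}\big(m^{n-s}e^{-\beta/3}\big)^k,\]
with $C'$ independent of $i$ and $l$. The same bound holds for $\nu(E_l)$, and it is summable in $l$. Thus $\nu(Z)=0$, a contradiction. Since $\beta/(3\log m)\geq c^n\Lambda^{1-n}$ for an absolute $c>0$, the theorem holds for $\Omega$.

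By scaling, it holds for all bounded open sets. In general, let $Z_R$ be the set obtained for $\Omega\cap B_R$, and take $Z=\partial\Omega\cap\bigcup_{R\in\mathbb N}Z_R$. This set carries every exit law, because a path that exits in finite time is bounded. \qed

\medskip

Since $Z$ does not depend on the coefficients, it also controls nonlinear equations. Note that $F(H)\geq0$ if and only if Pucci's maximal operator with constants $1$ and $\Lambda$ is nonnegative at $H$.

\begin{corollary} Let $\Omega$ be bounded. Suppose that $u\in C(\Omega)$ is bounded above and $F(D^2u)\geq0$ in the viscosity sense. If $\limsup_{x\to z}u(x)\leq0$ for every $z\in Z$, then $u\leq0$ in $\Omega$.
\end{corollary}

\begin{proof} Fix $x\in\Omega$ and $\epsilon>0$. We may assume that $x\in U_1$. Let $h_i$ solve $F(D^2h_i)=0$ in $U_i$ with boundary values $u$, so that $u\leq h_i$. By a partition of unity, there is a smooth $a_i:U_i\to\Cone$ with $\tr a_i=1$ and $\tr(a_iD^2h_i)\geq-\epsilon$. Start at $x$, and run the diffusion with covariance $a_i$ between the exit times $\tau_{i-1}$ and $\tau_i$ of $U_{i-1}$ and $U_i$, where $\tau_0=0$. This defines a $\Lambda$-martingale. By It\^o's formula, $u(x)\leq\EE u(X_{\tau_i})+\epsilon\,\EE\tau/2$. Theorem \ref{main} and Fatou's lemma give $u(x)\leq\epsilon\,\EE\tau/2$. Finally, $\EE\tau$ is bounded independently of $\epsilon$ by \eqref{life}.
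\end{proof}

\section{Bounding Bourgain's constant from above}\label{sec:above}

The rest of the paper is independent of \S\S\ref{sec:contact}--\ref{sec:main}, and we reuse some letters. Let $Q_0=(0,1)^n$. Cubes are open and may have any orientation. Call a symmetric matrix $H$ \emph{admissible} if $\tr(aH)<0$ for some $a\in\Cone$.

\begin{theorem}\label{reduce} Let $\Lambda>1$ and $n-2<s<n$. Suppose that for arbitrarily small $r>0$ there is $u\in C^\infty(\RR^n)$ such that
\begin{enumerate}
\item $u=-|x|^2/2$ outside $Q_0$;
\item $D^2u$ is admissible at every point;
\item $\Delta u\leq-r^{-2}$ on each of at least $r^{-s}$ disjoint cubes of side $r$ in $Q_0$.
\end{enumerate}
Then $b(n,\Lambda)\leq n-s$.
\end{theorem}

For a symmetric matrix field $\Sigma$, write $\DD\Sigma=\sum\partial_{ij}\Sigma_{ij}$. The equation $\DD\Sigma=0$ says that Lebesgue measure is invariant for the operator $\sum\Sigma_{ij}\partial_{ij}$. We need a way to cut off solutions.

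\begin{lemma}\label{cutoff} Let $\Sigma$ be smooth with $\DD\Sigma=0$ in $B_{3\rho}$. Suppose that $\Sigma=hI$, with $|h|\leq\epsilon$, on $\{\rho/2<|x|<3\rho\}$. Then there is a smooth symmetric field $\Sigma'$, supported in $B_{2\rho}$, such that $\DD\Sigma'=0$, $\Sigma'=\Sigma$ on $B_\rho$, and $\|\Sigma'\|\leq C_n\epsilon$ outside $B_\rho$.
\end{lemma}

\begin{proof} By scaling, let $\rho=1$, and put $W=\{1<|x|<2\}$. We use Bogovski\u{\i}'s theorem \cite[\S III.3]{Galdi}: each $f\in C_c^\infty(W)$ of mean zero is the divergence of a vector field $V\in C_c^\infty(W)$ with $\|V\|_{W^{1,2n}}\leq C_n\|f\|_{L^{2n}}$. In particular, $\|V\|_\infty\leq C_n\|f\|_\infty$.

Let $\chi\in C_c^\infty(B_2)$ equal $1$ near $\overline{B_1}$. Then $f=\DD(\chi\Sigma)$ belongs to $C_c^\infty(W)$ and is orthogonal to affine functions. Since $h$ is harmonic, $|f|\leq C_n\epsilon$. Write $f=\operatorname{div}V$ as above. As $\int V_i=-\int x_if=0$, the theorem applies again to each $V_i$. After symmetrizing, we get a matrix field $E\in C_c^\infty(W)$ with $\DD E=f$ and $\|E\|\leq C_n\epsilon$. Take $\Sigma'=\chi\Sigma-E$.
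\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}] Constants denoted by $c$ or $C$, with or without subscripts, depend only on $n$ and $\Lambda$. Fix a small $r$ and a function $u$ as in the statement. Let $x_i$ be the centers of the cubes.

\smallskip
\emph{Step 1. A diffusion that rarely visits the cubes.} Since $\Cone$ is convex, a partition of unity gives a smooth $a:\RR^n\to\Cone$ with $\tr a=n$ and $\tr(aD^2u)\leq0$, such that $a=I$ on each $B(x_i,r/3)$ and outside $B_n$. Let $R$ be large, and regard $a$ as a field on the torus of side $3R^2$. The corresponding diffusion has a smooth positive invariant density $\mu$. Thus $\DD(\mu a)=0$. Normalize $\mu(Re_1)=1$.

On $\{n<|x|<R^2\}$, the function $\mu$ is harmonic. Its flux through spheres is zero by the divergence theorem. A positive harmonic function on $\RR^n\setminus\{0\}$ with zero flux is constant, by the theorems of B\^ocher and Liouville. So Harnack compactness shows that, as $R\to\infty$, the supremum of $|\mu-1|$ on $\{R/2<|x|<3R\}$ tends to $0$, uniformly in $a$.

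Because $\Lambda>1$, the matrix $I$ is interior to $\Cone$. Fix $R=R(n,\Lambda)$ large, apply Lemma \ref{cutoff} to $\mu a-I$ with $\rho=R$, and add $I$. We obtain a smooth $\Xi:\RR^n\to\Cone$ with
\[\DD\Xi=0,\qquad \Xi=\mu a\ \text{ on }B_R,\qquad \Xi=I\ \text{ off }B_{2R}.\]
Pairing $\DD(\Xi-I)=0$ with $|x|^2$ gives $\int\tr(\Xi-I)=0$, so $\int_{Q_0}\mu\leq|B_{2R}|$. Pairing $\DD\Xi=0$ with the compactly supported function $u+|x|^2/2$ then gives
\[r^{-2}\sum_i\int_{B(x_i,r/3)}\mu\leq-\int_{Q_0}\mu\tr(aD^2u)=n\int_{Q_0}\mu\leq C.\]
Keep the $N=\lfloor r^{-s}/2\rfloor$ balls with the smallest integrals. Each of these integrals is at most $Cr^2/N$. Since $\mu$ is positive and harmonic in the balls,
\[\mu\leq C_1r^{2-n}/N\quad\text{on }B(x_i,r/4),\quad1\leq i\leq N.\]

\smallskip
\emph{Step 2. Equalizing the balls.} Apply Lemma \ref{cutoff} to $\Xi$ around each $x_i$, with $\rho=r/12$, and call the results $\Xi_i$. Put $\sigma=C_2r^{2-n}/N$, with $C_2$ large. Since $s>n-2$, we have $\sigma\leq1$ for small $r$. Define
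\[\Sigma(x)=\frac1{1+\sigma}\Big(\Xi+\sigma I-\sum_{i=1}^N\Xi_i\Big)(2Rx).\]
Then $\DD\Sigma=0$ and $\Sigma=I$ off $B_1$. If $C_2/C_1$ is large enough, $\Sigma$ takes values in $\Cone$. Set
\[\lambda=\frac r{96R},\qquad f_i(x)=\frac{x_i}{2R}+\lambda x,\qquad\theta=\frac\sigma{1+\sigma},\qquad p=\theta\lambda^{n-2}.\]
The balls $f_i(B_4)$ have disjoint closures in $B_1$, and $\Sigma=\theta I$ on them. We take $C_2$ so large that also
\begin{equation}\label{Np}2\leq Np\leq C.\end{equation}

\smallskip
\emph{Step 3. The domain and the operator.} Let $\Sigma_0=I$. Let $\Sigma_{k+1}$ equal $\theta\,\Sigma_k\circ f_i^{-1}$ on each $f_i(B_4)$, and let it equal $\Sigma$ elsewhere. Each $\Sigma_k$ is smooth, takes values in $\Cone$, equals $I$ off $B_1$, and satisfies $\DD\Sigma_k=0$. Put $L_kv=\tr(\Sigma_kD^2v)$.

For a word $\alpha=i_1\cdots i_k$, write $f_\alpha=f_{i_1}\circ\dots\circ f_{i_k}$. Put $K_k=\bigcup_{|\alpha|=k}f_\alpha(\overline{B_1})$ and $K=\bigcap_kK_k$. For $l\geq k$, we have $L_l=L_k$ off $K_k$. Hence the $L_k$ converge to an operator $L$ with smooth coefficients on the domain $\Omega=B_4\setminus K$. Let $\omega$ be its harmonic measure with pole $x_0\in\partial B_3$.

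For $0\leq\phi\in C_c^\infty(B_2)$, let $v=G_k\phi\geq0$ solve $-L_kv=\phi$ in $B_4$ with zero boundary values. Since $\DD\Sigma_k=0$, integration by parts gives $\int\phi=-\int_{\partial B_4}\partial_\nu v$. In $\{2<|x|<4\}$, the function $v$ is harmonic, so this flux determines its spherical means. By Harnack's inequality and the gradient estimate,
\begin{equation}\label{green}c\int\phi\leq G_k\phi\leq C\int\phi,\qquad|\nabla G_k\phi|\leq C\int\phi\qquad\text{on }W:=\{\tfrac52\leq|x|\leq\tfrac72\},\end{equation}
uniformly in $k$. Fix a smooth $\zeta\geq0$ of integral $1$, supported in $\{1<|x|<2\}$, and put $\zeta_\alpha=\lambda^{-n|\alpha|}\zeta\circ f_\alpha^{-1}$.

\smallskip
\emph{Step 4. Upper bound for $\omega$.} Let $l\geq k=|\alpha|$. On $f_\alpha(B_2\setminus\overline{B_1})$, we have $L_l=\theta^k\Delta$. Comparison with the Green potential of $\theta^{-k}\zeta_\alpha$ in that annulus gives
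\[G_l\zeta_\alpha\geq c\,\theta^{-k}\lambda^{(2-n)k}=cp^{-k}\quad\text{on }f_\alpha(\partial B_{3/2}).\]
By \eqref{green} and optional stopping, the $L_l$-diffusion from $x_0$ meets this sphere before $\partial B_4$ with probability at most $Cp^k$. The $L$-diffusion has the same law until it meets $K_l$. A path that exits $\Omega$ in $f_\alpha(K)$ meets the sphere before $K_l$ for all large $l$. Therefore
\begin{equation}\label{upper}\omega(f_\alpha(K))\leq Cp^{|\alpha|}.\end{equation}

\smallskip
\emph{Step 5. The Cantor set is hit.} Let $\phi_k=N^{-k}\sum_{|\alpha|=k}\zeta_\alpha$ and $v_k=G_k\phi_k$. We claim that $\sup_k\|v_k\|_\infty<\infty$. Choose $\chi\in C_c^\infty(B_{7/2})$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{5/2}$, and put
\[\tilde v=\frac1{Np}\sum_{i=1}^N(\chi v_k)\circ f_i^{-1}.\]
Since $\theta\lambda^{-2}/(Np)=\lambda^{-n}/N$, the function $L_{k+1}(v_{k+1}-\tilde v)$ vanishes off $\bigcup_if_i(W)$. On that set it is bounded independently of $k$, by \eqref{green}, and $L_{k+1}=\theta\Delta$ there. Comparing with a multiple of $16-|x|^2$, we get $v_{k+1}\leq\tilde v+M$, where $M$ may depend on $r$ but not on $k$. By \eqref{Np},
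\[\|v_{k+1}\|_\infty\leq\tfrac12\|v_k\|_\infty+M,\]
which proves the claim.

Now $Lv_k=0$ off $\bigcup_{|\alpha|=k}f_\alpha(\overline{B_2})$. So the $L$-diffusion from $x_0$ meets this set before $\partial B_4$ with probability at least $v_k(x_0)/\|v_k\|_\infty$. By \eqref{green} and the claim, this is bounded below independently of $k$. The sets decrease to $K$, and hence $\omega(K)>0$.

\smallskip
\emph{Conclusion.} A ball of radius $\lambda^k$ meets at most one set $f_\alpha(K)$ with $|\alpha|=k$. By \eqref{upper}, the nonzero measure $\omega|_K$ vanishes on all sets of dimension less than $\log p/\log\lambda$. By \eqref{Np}, this ratio tends to $s$ as $r\to0$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}

In this section, $C$ depends only on $n$. Harmonic measure on a ball shows that $b(n,\Lambda)\leq1$. So we may assume that $\Lambda=8nM$, with $M$ large depending on $n$. Put $\epsilon=M^{-2n}$. All of our functions will satisfy
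\begin{equation}\label{star}\lambda_{\min}(D^2u)<0\quad\text{and}\quad\|D^2u\|\leq8M\,|\lambda_{\min}(D^2u)|.\end{equation}
This makes $D^2u$ admissible: use $a=I+(\Lambda-1)e\otimes e$, where $e$ is a unit eigenvector for $\lambda_{\min}$. A \emph{cell} is a cube on which $D^2u$ is constant. To \emph{refine} a cell means to change $u$ smoothly on a compact subset of it while keeping \eqref{star}. Matrices are written in the coordinates of the cell.

We combine two familiar tools. One is a radial supersolution, as in \cite{ASS}. The other is a staircase laminate \cite{Faraco}; laminates that split diagonal entries in rounds are used for Pucci's operators in \cite{CTW}. The radial step increases the Hessian much faster than it shrinks the cells, but it leaves a thin shell with only $n-1$ concave directions. The laminate recovers most of that shell.

\begin{lemma}[splitting]\label{split} Let $Q$ be a cell of side $\ell$ whose Hessian $H$ is diagonal, with entries in $[-2t,2Mt]$. Fix $j$, and suppose that $H_{ii}\leq-t<0$ for some $i\neq j$. Put $q=(H_{jj}+2t)/(2Mt+2t)$. We can refine $Q$ so that disjoint parallel cells of side $\epsilon^3\ell$ cover all but a fraction $C\epsilon$ of it. On each of them, the Hessian is $H$ with $H_{jj}$ replaced by $2Mt$ or by $-2t$. These two kinds of cells fill fractions at most $q$ and $1-q$ of $Q$, respectively.
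\end{lemma}

\begin{proof} Let $\ell=1$. The $1$-periodic function equal to $2Mt$ on $[0,q)$ and to $-2t$ on $[q,1)$ has mean $H_{jj}$. Mollify it at scale $\epsilon$, and write the result as $H_{jj}+g''$, where $g$ is periodic and $|g|+|g'|\leq CMt$. Choose $\chi\in C_c^\infty(Q)$ with $0\leq\chi\leq1$, with $\chi=1$ at distance at least $\epsilon$ from $\partial Q$, and with $|D^k\chi|\leq C\epsilon^{-k}$ for $k=1,2$. Add $\epsilon^4\chi(x)g(x_j/\epsilon^2)$ to $u$. The new Hessian differs from $H+\chi g''e_j\otimes e_j$ by at most $CM\epsilon t\leq t/2$. So its norm is at most $3Mt$, its $(i,i)$ entry is at most $-t/2$, and \eqref{star} holds.

Keep the grid cubes of side $\epsilon^3$ that lie in $\{\chi=1\}$ and at distance at least $\epsilon^3$ from the hyperplanes where the rescaled step function jumps.
\end{proof}

\begin{lemma}[recovery]\label{recover} Let $Q$ be a cell of side $\ell$ with Hessian $\operatorname{diag}(h,-t,\dots,-t)$, where $t>0$ and $-t\leq h\leq Mt$. We can refine $Q$ so that all but a fraction $CM^{2-n}$ of it is covered by finitely many disjoint cells, each with side at least $\ell e^{-C\log^2M}$ and Hessian $-t'I$ for some $t'\geq t$.
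\end{lemma}

\begin{proof} For $n=2$ there is nothing to prove, so let $n\geq3$. At the start, call the index $1$ \emph{high} and the other indices \emph{low}. After an index has been split, call it high if its entry is positive and low otherwise.

In one \emph{round}, apply Lemma \ref{split} with $j=1,\dots,n$ in turn, each time to all current cells, and then replace $t$ by $2t$. Abandon a cell as soon as it has $n-1$ high indices. Set a cell aside as finished if all its indices are low at the end of a round. At the start of each round, low entries equal $-t$ and high entries lie in $[-t,Mt]$. Every current cell has at least two low indices, so Lemma \ref{split} always applies.

Follow a uniformly random point of $Q$. Given its past, a low index becomes high at a splitting with probability at most $1/(2M)$. A high index stays high with probability at most $(M+2)/(2M+2)\leq2/3$. Hence a point that starts a round goes on to the next one with probability at most $1-3^{-n}$. From any moment, the expected number of further splittings is therefore at most $C$, and the probability of a further change from low to high is at most $C/M$. Abandonment requires $n-2$ such changes, so it has probability at most $(C/M)^{n-2}$.

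Stop after $J=\lceil3^nn\log M\rceil$ rounds. The cells still current fill a fraction at most $M^{-n}$, and the splittings lose a fraction at most $CJ\epsilon$. Every finished cell has side at least $\epsilon^{3nJ}\ell$.
\end{proof}

\begin{lemma}[one cycle]\label{cycle} Starting from $u=-|x|^2/2$, we can refine $Q_0$ to obtain finitely many disjoint cells $Q_i$, with sides $\ell_i\leq1/M$ and Hessians $-t_iI$, such that
\[V:=\sum_i|Q_i|\geq1-CM^{1-n}\log M\quad\text{and}\quad\sum_i|Q_i|\log(t_i\ell_i^2)>0.\]
\end{lemma}

\begin{proof} Inscribe a ball in $Q_0$. Tile the rest, up to volume $C\epsilon$, by cubes of side $\epsilon$, and repeat in each cube after rescaling. The volume of successive generations decays geometrically. After finitely many generations, we have disjoint balls $B$, with radii $\rho_B$, such that
\begin{equation}\label{pack}\sum|B|\geq1-C\epsilon,\qquad\sum|B|\log(1/\rho_B)\leq C\log M.\end{equation}

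Consider one of them. After rescaling and subtracting an affine function, it is $B_1$ and $u=-|x|^2/2$. Fix a smooth $\varphi$ with $0\leq\varphi'\leq2$, $\varphi=0$ on $(-\infty,1/10]$, and $\varphi=1$ on $[1,\infty)$. Let $\kappa\geq1$ be chosen below, and put $d=2\kappa(\log M)/M$. Replace $u$ by the radial function that agrees with it near $\partial B_1$ and has radial derivative $-\rho\,t(\rho)$, where
\[t(\rho)=M^{\kappa\varphi((1-\rho)/d)}.\]
Then $0\leq-t'\leq Mt$. The Hessian has the eigenvalue $-t$ in the $n-1$ tangential directions and the eigenvalue $-t-\rho t'\in[-t,Mt]$ in the radial direction. Also $|D^3u|\leq CM^2t$. On the core $B_{1-d}$, the Hessian is $-M^\kappa I$.

Tile $B_1$, up to volume $C\epsilon$, by cubes of side $\epsilon^4$. Those contained in the core are cells, and we keep them. On each other cube, replace $u$ by $u+\chi(P-u)$. Here $P$ is the quadratic Taylor polynomial of $u$ at the center, and $\chi$ is the cutoff from Lemma \ref{split}, rescaled to the cube. The Hessian changes by at most $C\epsilon^2M^2t\leq t/2$, so \eqref{star} persists. Tile $\{\chi=1\}$ by cubes of side $\epsilon^5$ aligned with the eigenvectors of $D^2P$, again losing a fraction at most $C\epsilon$. Apply Lemma \ref{recover} to each of these cubes.

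Do this in every ball. The cubes outside the cores have total volume at most $Cd$, so
\[1-V\leq C\epsilon+CdM^{2-n}.\]
All $t_i$ are at least $1$, and $t_i=M^\kappa$ on volume at least $1/2$. By \eqref{pack} and the bound on the sides in Lemma \ref{recover},
\[\sum_i|Q_i|\log(t_i\ell_i^2)\geq\tfrac12\kappa\log M-C\log M-Cd\log^2M,\]
with $C$ independent of $\kappa$. Choose $\kappa=\kappa(n)$ large, and then take $M$ large.
\end{proof}

We can now prove the theorem. After a similarity and multiplication by $t$, Lemma \ref{cycle} applies to any cell with Hessian $-tI$. Iterate it $k$ times. The resulting cells are indexed by words $i_1\cdots i_k$, and have side $\ell=\prod\ell_{i_j}$ and Hessian $-tI$ with $t=\prod t_{i_j}$. Apply the weak law of large numbers with the weights $|Q_i|/V$. For large $k$, the cells with $t\ell^2\geq1$ have total volume at least $V^k/2$.

If one cycle has $J$ cells, the sides take at most $(k+1)^J$ values. Hence, for some $r\leq M^{-k}$, the number of cells of side $r$ on which $\Delta u\leq-r^{-2}$ is at least
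\[\frac{V^k}{2(k+1)^J}\,r^{-n}\geq r^{-n+CM^{1-n}}\]
once $k$ is large. Theorem \ref{reduce} gives $b(n,\Lambda)\leq CM^{1-n}\leq C_n\Lambda^{1-n}$. \qed

\section{Proof of Theorem \ref{high}}\label{sec:high}

Fix $\Lambda>1$, and put $\kappa=(\Lambda-1)/(\Lambda+1)$. Let $\|H\|_1$ be the sum of the absolute values of the eigenvalues of $H$. Taking $a=\Lambda$ on the negative eigenspaces of $H$ and $a=1$ on the others shows that
\begin{equation}\label{trace}\tr H<\kappa\|H\|_1\quad\Longrightarrow\quad H\text{ is admissible}.\end{equation}
In high dimensions, a sum of independent waves satisfies this inequality off an exponentially small set. We use such a sum in place of the laminate.

Let $d=\lfloor n/4\rfloor$. Let $P_0$ be the orthogonal projection onto the first $2d$ coordinates, and $P_1$ the projection onto the next $2d$. Recall that $\|P_jHP_j\|_1\leq\|H\|_1$.

\begin{lemma}\label{wave} There is $\gamma=\gamma(\Lambda)>0$ such that, for all large $n$, there exist $\psi\in C_c^\infty(Q_0)$, $\ell\leq e^{-2}$, and $M\geq\ell^{-2}$ with the following properties. At every point,
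\begin{equation}\label{wave1}\Delta\psi\leq\kappa\|P_0D^2\psi P_0\|_1+\tfrac14.\end{equation}
On disjoint axis-parallel cubes in $Q_0$ of side $\ell$ and total volume at least $1-e^{-\gamma n}$,
\begin{equation}\label{wave2}P_1D^2\psi P_1=0,\qquad\Delta\psi\leq-M,\qquad\|D^2\psi\|_1\leq M^{3/2}.\end{equation}
\end{lemma}

\begin{proof} Let $\xi_1,\xi_2,\xi_3\in\RR^2$ be unit vectors with sum zero, and let $g(y)=\sum_j\cos(\xi_j\cdot y)$. This function is periodic, and $\Delta g=-g$. The means of $g$ and $|\nabla g|^2$ are $0$ and $3/2$. The matrices $\xi_j\otimes\xi_j$ are linearly independent, and three angles with sum zero cannot all have cosine zero. Hence $\|D^2g\|_1\geq c_0$ for an absolute constant $0<c_0\leq1$. The function $S(y)=\sum_{i=1}^dg(y_{2i-1},y_{2i})$ on $\RR^n$ therefore satisfies
\[\Delta S=-S,\qquad|S|\leq3d,\qquad|\nabla S|^2\leq9d,\qquad c_0d\leq\|D^2S\|_1\leq3d.\]

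Put $\eta=\kappa c_0/100$ and
\[\delta=e^{-\eta^2d/10},\qquad\ell=\delta^3,\qquad M=e^{9\eta^2d/10}.\]
Let $\varphi$ be smooth, with $0\leq\varphi'\leq2$, $\varphi(s)=0$ for $s\leq-4\eta d-1$, and $\varphi(s)=1$ for $s\geq-4\eta d$. Define
\[f(s)=\frac{e^{2\eta^2d}\varphi(s)}{\cosh(\eta(s+\eta d))},\qquad\Phi(s)=\int_{-\infty}^sf.\]
Then $|f'|\leq\eta f+4e^{-\eta^2d}$. Let $\chi\in C_c^\infty(Q_0)$ be a product of one-dimensional cutoffs at scale $\delta$, with $0\leq\chi\leq1$ and $\chi=1$ on $[\delta,1-\delta]^n$. Set
\[W(y)=S(y)-4d\big(1-\chi(\delta^2y)\big),\qquad\psi(x)=\delta^4\Phi\big(W(x/\delta^2)\big).\]
Where $\chi=0$, we have $W\leq-d$ and so $\psi=0$. With $y=x/\delta^2$,
\[D^2\psi=f(W)D^2W+f'(W)\nabla W\otimes\nabla W.\]

Since $\delta$ is exponentially small, $|\nabla(W-S)|$ and $\|D^2(W-S)\|_1$ tend to $0$ uniformly as $n\to\infty$. In particular, $|\nabla W|^2\leq10d$. Where $f(W)>0$, we have $S\geq W\geq-4\eta d-1$, and so $\Delta W\leq5\eta d$. It follows that, uniformly,
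\[\Delta\psi\leq15\eta d\,f(W)+o(1),\qquad\|P_0D^2\psi P_0\|_1\geq\tfrac12c_0d\,f(W)-o(1).\]
Since $15\eta\leq\kappa c_0/2$, this proves \eqref{wave1}.

Next suppose that
\begin{equation}\label{typical}x\in(\delta,1-\delta)^n,\qquad|S(y)|\leq\eta d/10,\qquad|\nabla S(y)|^2\geq d.\end{equation}
Then $W=S$ near $y$, so $P_1D^2\psi P_1=0$. For large $n$, we have $M\leq f(S)\leq2M^{11/9}$ and $f'(S)\leq-\eta f(S)/2$. Hence
\[\Delta\psi\leq\Big(\frac{\eta d}{10}-\frac{\eta d}2\Big)f(S)\leq-M,\qquad\|D^2\psi\|_1\leq12d\,f(S)\leq M^{3/2}.\]
Thus \eqref{typical} implies \eqref{wave2}.

If $x$ is uniform in $Q_0$, then $S(y)$ and $|\nabla S(y)|^2$ are sums of $d$ independent bounded variables, with means $o(1)$ and $3/2+o(1)$, respectively. By Hoeffding's inequality, the set where
\[x\in[2\delta,1-2\delta]^n,\qquad|S(y)|\leq\eta d/20,\qquad|\nabla S(y)|^2\geq5d/4\]
has volume at least $1-e^{-\gamma n}$, for some $\gamma=\gamma(\Lambda)>0$. On a cube of side $\ell$, the variable $y$ changes by at most $\sqrt n\,\delta$. So \eqref{typical} holds throughout every grid cube of side $\ell$ that meets this set.
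\end{proof}

We now iterate the lemma, alternating the two blocks of coordinates so that consecutive Hessians cannot cancel. Write $P_k=P_{k\bmod2}$ and $t_k=nM^k$. Let $\psi_k=\psi$ for even $k$, and let $\psi_k$ be $\psi$ with the two blocks exchanged for odd $k$. We construct functions $u_k$ with admissible Hessians, together with disjoint cubes of side $\ell^k$ on which
\begin{equation}\label{induct}\Delta u_k\leq-t_k,\qquad\|P_kD^2u_kP_k\|_1\leq t_k/2,\qquad\|D^2u_k\|_1\leq2M^{1/2}t_k.\end{equation}
For $k=0$, take $u_0=-|x|^2/2$ and the cube $Q_0$.

To define $u_{k+1}$, add $t_k\ell^{2k}\psi_k((x-z)/\ell^k)$ to $u_k$ on each cube $z+\ell^kQ_0$ of generation $k$. On such a cube, let $H=D^2u_k$, and let $N$ be the Hessian of the new term. By \eqref{wave1} and \eqref{induct},
\[\tr(H+N)\leq-\tfrac34t_k+\kappa\|P_kNP_k\|_1\leq-\tfrac14t_k+\kappa\|H+N\|_1.\]
So $D^2u_{k+1}$ is admissible by \eqref{trace}. The cubes of generation $k+1$ are the rescaled copies of the cubes from Lemma \ref{wave}, with the blocks exchanged for odd $k$. On them, \eqref{wave2} and $M\geq16$ give $\Delta u_{k+1}\leq-t_{k+1}$ and
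\begin{align*}
\|P_{k+1}(H+N)P_{k+1}\|_1&\leq\|H\|_1\leq2M^{1/2}t_k\leq t_{k+1}/2,\\
\|H+N\|_1&\leq(2M^{1/2}+M^{3/2})t_k\leq2M^{1/2}t_{k+1}.
\end{align*}
This completes the induction.

Put $r=\ell^k$. Then $t_k\geq r^{-2}$. Since $\ell\leq e^{-2}$, the number of cubes of generation $k$ is at least
\[(1-e^{-\gamma n})^kr^{-n}\geq r^{-n+e^{-\gamma n}}.\]
Theorem \ref{reduce} gives $b(n,\Lambda)\leq e^{-\gamma n}$. \qed

\section{Coda}\label{sec:coda}

Our estimates determine orders of magnitude but not the constants in them. We do not know whether $\Lambda^{n-1}b(n,\Lambda)$ converges as $\Lambda\to\infty$, even in the plane. Nor do we know the exact exponential rate of decay of $b(n,\Lambda)$ in $n$ for any $\Lambda>1$.

\end{document}
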